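\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2cm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator*{\osc}{osc}
\newcommand{\R}{\mathbb{R}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}

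\title[Quantum confinement for generic structures]{Quantum confinement for generic sub-Riemannian structures of every rank and dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Boscain and Laurent conjectured that the intrinsic Laplacian of a sub-Riemannian manifold is essentially self-adjoint on the complement of the singular set. The available criteria treat singular sets which are smooth hypersurfaces. The singular set of a generic structure is only stratified, and its codimension depends on the rank and on the dimension.

We decide the conjecture for generic structures on closed manifolds, in every rank and dimension. It is true for generic almost-Riemannian manifolds of any dimension. For distributions of rank $k$ on an $n$-manifold it is generically true with one family of exceptions. These occur when $n$ is not the dimension of a free nilpotent Lie algebra on $k$ generators, but differs from the dimension of a non-abelian one by at most $3$ (by at most $2$ if $k\le3$). In the exceptional dimensions the conjecture fails on a non-empty open set of structures, and we determine which generic structures violate it.
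\end{abstract}

\maketitle

\section{Introduction}

\subsection{The problem and earlier results}

This paper concerns the intrinsic Laplacian of a sub-Riemannian manifold whose growth vector is not constant. We work with the following structures.

\begin{definition}
Let $M$ be a closed connected manifold of dimension $n$, and let $E$ be a Euclidean vector bundle of rank $k$ over $M$, with $2\le k\le n$. A \emph{structure of type $(k,n)$} is a smooth morphism $A:E\to TM$, injective if $k<n$, such that the images of the sections of $E$ are bracket generating. It is called \emph{almost-Riemannian} if $k=n$. A property is \emph{generic} if, for all $M$ and $E$, it holds on a residual set of structures in the $C^\infty$ topology.
\end{definition}

We write $X_1,\dots,X_k$ for the image of a local orthonormal frame of $E$, and $\nabla u=(X_1u,\dots,X_ku)$. Let $\cD^j_x$ be the span at $x$ of the brackets of length at most $j$, and let $\cD=\cD^1$. The \emph{singular set} $\cZ$ consists of the points near which some $\dim\cD^j_x$ is not constant. On $M\setminus\cZ$ there is a canonical smooth measure $\omega$, Popp's volume~\cite{BR}. For an almost-Riemannian structure with $A$ invertible off $\cZ$ it is the Riemannian volume. The intrinsic Laplacian is
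\[
\Delta=\sum_{i=1}^k\big(X_i^2+\dive_\omega(X_i)X_i\big),\qquad D(\Delta)=C_c^\infty(M\setminus\cZ)\subset L^2(M,\omega).
\]
If $\Delta$ is essentially self-adjoint, the Schr\"odinger evolution needs no boundary condition at $\cZ$, although geodesics reach $\cZ$ in finite time. This is called \emph{quantum confinement}.

Boscain and Laurent~\cite{BL} discovered it on almost-Riemannian surfaces of step two and in the Martinet model. They conjectured that it is a general feature of structures which degenerate along a hypersurface. In~\cite{FPR} the conjecture is stated for the equiregular region of any sub-Riemannian manifold. We address two questions.

\begin{center}
\textit{Question 1: Is $\Delta$ essentially self-adjoint on a generic almost-Riemannian manifold of arbitrary dimension?}
\end{center}

\begin{center}
\textit{Question 2: For which generic structures of type $(k,n)$ is $\Delta$ essentially self-adjoint?}
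\end{center}

Prandi, Rizzi and Seri~\cite{PRS} proved the conjecture for regular almost-Riemannian structures, and Franceschi, Prandi and Rizzi~\cite{FPR} proved it for Popp-regular sub-Riemannian structures. In both theorems $\cZ$ is a smooth hypersurface, everywhere transverse to $\cD$. Beschastnyi and Quan~\cite{BQ}, whose work is our starting point, built a pseudodifferential calculus for $\alpha$-Grushin manifolds. They obtained from it a self-adjointness criterion and self-adjoint extensions for $\Delta$ and its curvature perturbations, extending~\cite{BP,BBP,GMP}. There too the singular set is a smooth hypersurface with a product neighbourhood. The difficulties caused by points where $\cD$ is tangent to $\cZ$ are discussed in~\cite{FPR2,BBP}. The closure of certain perturbations of $\Delta$ on surfaces with such points was found in~\cite{Bes}.

These hypotheses are not generic. Tangency points are stable already in dimensions two and three~\cite{ABS,BCGM}. From dimension four on, the singular set of a generic almost-Riemannian manifold need not be a manifold, since it is modelled on the varieties $\{\det=0\}$. For most types $(k,n)$ the singular set has higher codimension, and it may have two components which meet.

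\subsection{Main results and methods}

Our first theorem answers Question 1.

\begin{thm}\label{thm:ars}
The Laplace--Beltrami operator of a generic closed almost-Riemannian manifold, of any dimension, is essentially self-adjoint on $C^\infty_c(M\setminus\cZ)$.
\end{thm}

To answer Question 2, let $n_j$ be the dimension of the free nilpotent Lie algebra of step $j$ on $k$ generators. Thus $n_0=0$, $n_1=k$ and $n_2=k(k+1)/2$. Define $s,p,q,\kappa$ by
\[
n_{s-1}<n\le n_s,\qquad p=n-n_{s-1},\qquad q=n_s-n,\qquad
\kappa=\begin{cases}2,&k\le3,\\3,&k\ge4.\end{cases}
\]
The singular set of a generic structure is the union of
\[
\cZ_-=\{x:\dim\cD^{s-1}_x<n_{s-1}\}\qquad\text{and}\qquad\cZ_+=\{x:\dim\cD^s_x<n\}.
\]
When non-empty, these sets have codimensions $p+1$ and $q+1$. Note that $\cZ_-=\emptyset$ if $s\le2$.

\begin{thm}\label{thm:main}
The following holds for a generic structure of type $(k,n)$.
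\begin{enumerate}
\item If $q=0$, then $\Delta$ is essentially self-adjoint.
\item If $q\ge1$, then $\Delta$ is essentially self-adjoint if and only if
\begin{equation}\label{eq:crit}
\big(p>\kappa\ \text{ or }\ \cZ_-=\emptyset\big)\qquad\text{and}\qquad\big(q>\kappa\ \text{ or }\ \cZ_+=\emptyset\big).
\end{equation}
\end{enumerate}
\end{thm}

Theorem~\ref{thm:ars} is the case $s=1$ of the first statement. More generally, that statement proves the conjecture for every generic structure whose singular set has codimension one.

Call a type $(k,n)$ \emph{exceptional} if $n\notin\{n_1,n_2,\dots\}$ and $|n-n_j|\le\kappa$ for some $j\ge2$.

\begin{thm}\label{thm:types}
If $(k,n)$ is not exceptional, then $\Delta$ is essentially self-adjoint for a generic structure of type $(k,n)$. If $(k,n)$ is exceptional, then every closed connected $n$-manifold which admits a distribution of rank $k$ carries a non-empty open set of structures of type $(k,n)$ for which $\Delta$ is not essentially self-adjoint.
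\end{thm}

The first exceptional dimensions are listed below.
\begin{center}
\begin{tabular}{c|l|l}
$k$&$n_1,n_2,\dots$&exceptional $n$\\\hline
$2$&$2,3,5,8,14,23,\dots$&$4,6,7,9,10,12,13,15,16,21,22,24,25,\dots$\\
$3$&$3,6,14,32,\dots$&$4,5,7,8,12,13,15,16,30,31,33,34,\dots$\\
$4$&$4,10,30,\dots$&$7,8,9,11,12,13,27,28,29,31,32,33,\dots$
\end{tabular}
\end{center}
The genericity conditions are explicit (see Subsection~\ref{subsec:generic}) and do not involve the metric on $E$. We make no claim about structures which violate them, and we do not study the spectrum.

The origin of $\kappa$ is the following. Along the main stratum of $\cZ_+$ the density of $\omega$ is comparable to the inverse of the Euclidean distance. A Euclidean tube of radius $\eps$ therefore has volume of order $\eps^q$. This has to be compared with $\eps^4$, the threshold known from Riemannian geometry~\cite{CdV,Mas}. If $k\le3$, the distribution cannot be transverse to a stratum of codimension four. The sub-Riemannian tube is then thinner than the Euclidean one, and the threshold moves by one.

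The case $q=0$ is harder, because every tube has infinite volume. We use three arguments there. At smooth points of $\cZ$, tangent to $\cD$ or not, we regularize by an average of inward translations. At the quadratic cone points of $\cZ$ where a certain Hessian is indefinite, we prove a Hardy inequality with constant larger than one. All remaining points lie in sets of effective codimension at least four, up to one logarithm. A removability lemma which tolerates this logarithm completes the proof.

Several ingredients are classical. The use of Hardy inequalities together with Agmon estimates follows~\cite{NN,PRS}. The regularization combines the commutator argument of Friedrichs~\cite{Fri} with one-sided translations as in~\cite{Sav}. Truncated test functions for removable singularities go back to Serrin~\cite{Ser}, and the iteration in Section~\ref{sec:failure} is of the kind used for potential estimates in~\cite{DM}. Generic growth vectors were studied in~\cite{VG}, and the integrability of Popp's volume near singular points in~\cite{GJ}.

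\subsection{Plan of the paper}

Section~\ref{sec:singular} describes the singular set and Popp's volume, and states the genericity conditions. Section~\ref{sec:sa} proves essential self-adjointness. Section~\ref{sec:failure} proves its failure in the remaining cases and completes the proofs of the theorems. The proof that our conditions are generic is deferred to Section~\ref{sec:jets}. Appendix~\ref{app} contains a sublevel set estimate.

\section{The singular set of a generic structure}\label{sec:singular}

We write $d$ for the Carnot--Carath\'eodory distance, $\BB(x,r)$ for its balls, and $W^\eps=\{d(\cdot,W)<\eps\}$. In a chart, $|\Omega|$ is the Lebesgue measure of a set $\Omega$ and $\dive$ is the Euclidean divergence.

\subsection{The bracket matrix and Popp's volume}

Let $\ff=\bigoplus_{j\ge1}\ff_j$ be the free Lie algebra on $e_1,\dots,e_k$. Substituting $X_i$ for $e_i$ turns $v\in\ff$ into a vector field, which we also call $v$. In a chart we obtain linear maps
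\[
B_j(x):\ff_{\le j}\to\R^n,\qquad B_j(x)v=v(x),
\]
with image $\cD^j_x$. Write $B=B_s=(P\,|\,Q)$, where $P=B_{s-1}$ and $Q$ is the restriction to $\ff_s$. We have $\dim\ff_s=p+q$.

Popp's volume is defined by the norms on the spaces $\cD^j/\cD^{j-1}$ which are induced from $E^{\otimes j}$ by the iterated bracket~\cite{BR}. The iterated bracket factors through $\ff_j$, and we give $\ff_j$ the quotient norm. Hence, where $P$ is injective and $B$ is surjective,
\begin{equation}\label{eq:popp}
\omega=\frac{dx}{\Phi},\qquad\Phi=\Phi_-\Phi_+,\qquad\Phi_-=\det(P^*P)^{1/2},\qquad\Phi_+=\det(\bar Q\bar Q^*)^{1/2}.
\end{equation}
Here $\bar Q:\ff_s\to(\im P)^\perp$ is $Q$ followed by the orthogonal projection. By the Cauchy--Binet formula, $\Phi^2$ is the sum of the squares of those $n\times n$ minors of $B$ which contain all columns of $P$. If $q=0$, then $\Phi=|\det B|$.

Let $\cG$ be the product of $GL(n)$ with the group of linear automorphisms of $\ff_{\le s}$ which preserve $\ff_{\le s-1}$. Its orbits in $\Hom(\ff_{\le s},\R^n)$ are the sets
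\[
\cO_{ij}=\{\rank P=n_{s-1}-i,\ \rank B=n-j\}.
\]
The group acts linearly on the above minors. Hence $\Phi(g\cdot B)\asymp\Phi(B)$ for $g$ in a compact subset of $\cG$. By the Leibniz rule, a change of chart or of frame replaces $B(x)$ by $g(x)\cdot B(x)$ with $g$ smooth. We put
\[
\cZ_{ij}=B^{-1}(\cO_{ij}),\qquad\Sigma_j=\{\rank B=n-j\}=\bigcup_i\cZ_{ij}.
\]

\subsection{The genericity conditions}\label{subsec:generic}

The first condition is

\smallskip
\noindent\textbf{(G1)} The map $x\mapsto B(x)$ is transverse to all the orbits $\cO_{ij}$.
\smallskip

Equivalently, $(g,x)\mapsto g\cdot B(x)$ is a submersion. This is an open condition. It implies that $\cZ_{00}$ is dense, so that $\cZ=\cZ_-\cup\cZ_+$. The $\cZ_{ij}$ are submanifolds, and the usual count for matrices of given rank gives the following codimensions.
\begin{equation}\label{eq:codim}
\begin{array}{c|c|c|c|c}
\cZ_{10}&\cZ_{01}&\cZ_{11}&i\ge2&j\ge2\\\hline
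p+1&q+1&p+q+1&\ge2(p+2)&\ge2(q+2)
\end{array}
\end{equation}

Suppose $q\ge1$. Then $\cO_{10}$ is dense among the matrices with $P$ not injective, and $\cO_{01}$ is dense among those with $B$ not surjective. Submersions are open, so $\cZ_{10}$ is dense in $\cZ_-$ and $\cZ_{01}$ is dense in $\cZ_+$. We call $\cZ_{10}$ and $\cZ_{01}$ the \emph{main strata}.

Suppose $q=0$. Near a point of $\Sigma_j$, the Schur complement of an invertible block of $B$ of size $n-j$ is a submersion $F$ with values in $\R^{j\times j}$, and $\Sigma_j=\{F=0\}$. After multiplying a row of $F$ by a non-vanishing function, we have
\begin{equation}\label{eq:det}
\omega=\frac{dx}{|f|},\qquad f=\det F.
\end{equation}
On $\R^{2\times2}$ the determinant is a quadratic form of signature $(2,2)$. The \emph{Hessian} at $x\in\Sigma_2$ is the quadratic form
\[
\mathsf H_x(t)=\det\Big(\sum_it_iX_iF(x)\Big),\qquad t\in\R^k.
\]
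Its rank, and whether it is indefinite, do not depend on the choices made.

\begin{definition}
A point $x$ of a submanifold $W$ of codimension $m$ is \emph{accessible} if either $2\le m\le4$ and $\cD_x+T_xW=T_xM$, or $m=3$, $k=2$ and $X_1,X_2,[X_1,X_2]$ span $T_xM/T_xW$.
\end{definition}

The other two conditions are

\smallskip
\noindent\textbf{(G2)} If $q=0$, the set $\{x\in\Sigma_2:\rank\mathsf H_x\le1\}$ lies in a countable union of submanifolds of dimension at most $n-5$.

\smallskip
\noindent\textbf{(G3)} If $q\ge1$, each non-empty main stratum of codimension at most $\kappa+1$ has an accessible point.

\begin{prop}\label{prop:generic}
\begin{enumerate}
\item Conditions \emph{(G1)--(G3)} are generic.
\item If $(k,n)$ is exceptional and $M$ admits a distribution of rank $k$, then some structure of type $(k,n)$ on $M$ satisfies \emph{(G1)} and has an accessible point on a main stratum.
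\end{enumerate}
\end{prop}

The proof is given in Section~\ref{sec:jets}. Until then we assume (G1).

\subsection{Volume estimates}

We use an elementary fact. By the Gram--Schmidt process, the volume spanned by $l$ independent standard Gaussian vectors in $\R^m$ is a product of independent $\chi$-distributed variables with $m,m-1,\dots,m-l+1$ degrees of freedom. Its moment of order $-t$ is therefore finite for $0\le t<m-l+1$.

\begin{lem}\label{lem:vol}
Let $q\ge1$. Then $\omega(M)<\infty$. If \eqref{eq:crit} holds, then $\Phi^{-3}$ is locally integrable with respect to $dx$. Near a point of a main stratum, $\Phi\asymp|F|$, where $F$ is a submersion defining the stratum.
\end{lem}

\begin{proof}
For a Gaussian matrix $(P\,|\,Q)$, conditioning on $P$ shows that $\Phi_-^{-t}\Phi_+^{-t'}$ has finite expectation if $0\le t<p+1$ and $0\le t'<q+1$. Locally, $\Phi_-\asymp1$ where $P$ is injective, and $\Phi_+\asymp1$ where $B$ is surjective. Thus $\Phi^{-1}$ is locally integrable on the space of matrices. Under \eqref{eq:crit}, so is $\Phi^{-3}$ near every $B(x)$. We pull back by the submersion $(g,x)\mapsto g\cdot B(x)$ and use $\Phi(g\cdot B)\asymp\Phi(B)$. This gives the first two claims.

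Near $\cZ_{10}$ we have $\Phi\asymp\Phi_-$, and near $\cZ_{01}$ we have $\Phi\asymp\Phi_+$. In each case the relevant matrix, $P$ or $\bar Q$, is smooth and has exactly one small singular value. That value is comparable to the norm of the Schur complement, which defines the stratum.
\end{proof}

\begin{lem}\label{lem:det}
On $\R^{j\times j}$, for all $t,\eta,\eps>0$,
\begin{align}
\big|\{|F|\le1,\ |\det F|\le t,\ |d_F\det|\le\eta\}\big|&\le Ct\eta^{1/2},\label{eq:det1}\\
\big|\{|F|\le\eps,\ |\det F|\le t\}\big|&\le C\eps^{j^2-j}t.\label{eq:det2}
\end{align}
\end{lem}

\begin{proof}
Let $V$ be the volume spanned by the first $j-1$ columns, with $V=1$ if $j=1$. As a function of the last column, $\det F$ is a linear form of norm $V$. In particular $V\le|d_F\det|$. So the first measure is at most
\[
Ct\int_{V\le\eta}V^{-1}\le Ct\eta^{1/2}\int V^{-3/2},
\]
where the first $j-1$ columns range over the unit ball. The last integral is finite by the fact above. Taking $\eta$ large and rescaling gives \eqref{eq:det2}.
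\end{proof}

\begin{lem}\label{lem:tube}
Let $(F,x')\in\R^m\times\R^{n-m}$ be local coordinates. Let $W\subset\{F=0\}$ be a compact subset of a submanifold of dimension $l$, and put $L_x=dF(\cD_x)$. For small $\eps$, the set $W^\eps$ is covered by $O(\eps^{-l})$ boxes $K_\eps(L_x)\times\{|x'-x'(x)|\le C\eps\}$ with $x\in W$, where
\[
K_\eps(L)=\{F\in\R^m:|F|\le C\eps,\ \dist(F,L)\le C\eps^2\}.
\]
\end{lem}

\begin{proof}
Choose a Euclidean $\eps$-net in $W$ with $O(\eps^{-l})$ points. Any $y\in W^\eps$ is joined to $W$ by a horizontal path of length less than $\eps$. This path stays within Euclidean distance $C\eps$ of a point $x$ of the net. Integrating along it gives $F(y)=\sum t_iX_iF(x)+O(\eps^2)$ with $|t|\le\eps$.
\end{proof}

\section{Essential self-adjointness}\label{sec:sa}

Since $-\Delta\ge0$, it is essentially self-adjoint if and only if $\Delta^*u=u$ has no non-zero solution~\cite[Theorem X.26]{RS}. Throughout this section we fix a real function
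\[
u\in L^2(M,\omega),\qquad\Delta u=u\quad\text{on }M\setminus\cZ.
\]
It is smooth on $M\setminus\cZ$ by hypoellipticity. We must show that $u=0$. Unless stated otherwise, norms and scalar products are those of $L^2(\omega)$.

\subsection{Tame points and thin sets}

Let $H^1_0$ be the closure of $C_c^\infty(M\setminus\cZ)$ in the norm $\|\varphi\|+\|\nabla\varphi\|$. A function which is Lipschitz for $d$ has bounded horizontal gradient~\cite{GN}, and multiplication by it preserves $H_0^1$. Below, ``Lipschitz'' always refers to $d$.

\begin{definition}
A point of $M$ is \emph{tame} if it has a neighbourhood $U\subset M$ such that $\chi u\in H^1_0$ for all $\chi\in C_c^\infty(U)$. A compact set $W\subset\cZ$ is \emph{thin} if
\[
\int_{W^\eps}\min(1,u^2)\,\omega=O\big(\eps^4\log(1/\eps)\big),\qquad\eps\to0.
\]
\end{definition}

The tame points form an open set containing $M\setminus\cZ$. Let $G$ be Lipschitz with compact support in this set. By density,
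\begin{equation}\label{eq:weak}
\langle\nabla u,\nabla(G\varphi)\rangle=-\langle u,G\varphi\rangle,\qquad\varphi\in H_0^1.
\end{equation}
Taking $\varphi=Gu$ gives
\begin{equation}\label{eq:energy}
\|\nabla(Gu)\|^2+\|Gu\|^2=\|u\nabla G\|^2,\qquad\text{and so}\qquad\|G\nabla u\|\le2\|u\nabla G\|.
\end{equation}

\begin{prop}\label{prop:remove}
If the points which are not tame lie in a countable union of thin sets, then $u=0$.
\end{prop}

\begin{proof}
If all points are tame, take $G=1$ in \eqref{eq:energy}. Otherwise apply Baire's theorem to the closed set of non-tame points. It gives a thin set $W$ and an open set $U$ such that $U$ contains a non-tame point, while all points of $U\setminus W$ are tame. We reach a contradiction by showing that $\chi u\in H_0^1$ for every $\chi\in C_c^\infty(U)$.

Put $\rho=d(\cdot,W)$. Let $\eta$ be the piecewise linear function of $\rho$ which is $0$ for $\rho\le\eps$ and $1$ for $\rho\ge2\eps$. For $N\ge1$ let
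\[
\tau(t)=\frac{t}{1+|t|/N}.
\]
Then $\tau(t)^2=t^2\tau'(t)$ and $|\tau(t)|\le N\min(1,|t|)$. Use $\chi^2\eta\,\tau(u)$ as a test function in \eqref{eq:weak}, and set $I=\int\chi^2\eta\,\tau'(u)|\nabla u|^2\omega$. Since $u\tau(u)\ge0$, we get
\[
I\le2I^{1/2}\|u\nabla\chi\|+\int\chi^2|\tau(u)|\,|\nabla\eta|\,|\nabla u|\,\omega.
\]
Let $a(\eps)$ be the norm of $u$ on $\{\eps/2\le\rho\le4\eps\}$. By \eqref{eq:energy}, the norm of $\chi\nabla u$ on $\{\eps\le\rho\le2\eps\}$ is at most $Ca(\eps)/\eps$. As $W$ is thin, the last integral is at most $CNa(\eps)\sqrt{\log(1/\eps)}$.

We have $\sum_la(2^{-l})^2<\infty$, and hence $\liminf_l\,l\,a(2^{-l})^2=0$. So the last integral tends to zero along a sequence $\eps\to0$. By Fatou's lemma,
\[
\int\chi^2\tau'(u)|\nabla u|^2\omega\le4\|u\nabla\chi\|^2.
\]
Letting $N\to\infty$ gives $\chi\nabla u\in L^2(\omega)$. Thinness also gives $\|\tau(u)\nabla\eta\|\to0$ for fixed $N$. Therefore the functions $\chi\eta\,\tau(u)\in H_0^1$ converge to $\chi u$ in the norm of $H^1_0$ when first $\eps\to0$ and then $N\to\infty$.
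\end{proof}

\subsection{Singular sets of higher codimension}

\begin{prop}\label{prop:high}
If $q\ge1$ and \eqref{eq:crit} holds, then $\Delta$ is essentially self-adjoint.
\end{prop}

\begin{proof}
Let $W$ be a small compact subset of a stratum $\cZ_{ij}\subset\cZ$ of codimension $m$. By Proposition~\ref{prop:remove} it suffices to show that $\omega(W^\eps)=O(\eps^4)$.

If the stratum is not a main one, then $m\ge7$ by \eqref{eq:crit} and \eqref{eq:codim}. H\"older's inequality and Lemma~\ref{lem:vol} give $\omega(W^\eps)\le C|W^\eps|^{2/3}\le C\eps^{14/3}$.

For a main stratum we have $m\ge\kappa+2$. Lemmas~\ref{lem:vol} and~\ref{lem:tube} give
\[
\omega(W^\eps)\le C\sup_{x\in W}\int_{K_\eps(L_x)}\frac{dF}{|F|}.
\]
This is $O(\eps^{m-1})$, which suffices if $m\ge5$. If $m=4$, then $k\le3$, so $L_x$ lies in a hyperplane of $\R^4$. The integral over each parallel hyperplane is $O(\eps^2)$, and $K_\eps(L_x)$ has thickness $O(\eps^2)$.
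\end{proof}

\subsection{Smooth points of a singular hypersurface}

For the rest of this section $q=0$, and we work in a neighbourhood where \eqref{eq:det} holds. Let $X$ be a smooth vector field and let $a$ be smooth where $f\ne0$. Expanding $\|X\varphi-a\varphi\|^2\ge0$ for real $\varphi\in C_c^\infty(\{f\ne0\})$ gives
\begin{equation}\label{eq:hardy}
\|X\varphi\|^2\ge\int\Big(a\frac{Xf}{f}-Xa-a\dive X-a^2\Big)\varphi^2\omega.
\end{equation}
With $a=Xf/f$ this becomes
\begin{equation}\label{eq:hardyf}
\|X\varphi\|^2\ge\int\Big(\frac{(Xf)^2}{f^2}-\frac{X^2f+Xf\dive X}{f}\Big)\varphi^2\omega.
\end{equation}

The first step is to show that $u$ has finite energy for Lebesgue measure.

\begin{lem}\label{lem:apriori}
The functions $\nabla u$ and $u\nabla f/f$ are locally in $L^2(dx)$, up to $\cZ$.
\end{lem}

\begin{proof}
Let $\chi$ be a cut-off function in the chart, and let $g(t)=\min(t/\sqrt\eps,\sqrt t)$. Apply \eqref{eq:energy} with $G=\chi\,(g(|f|)-\eps')_+$, and apply \eqref{eq:hardyf} to $Gu$ and each $X_i$. We have $g(t)^2\le t$ and $gg'\le1$. Letting $\eps'\to0$ by dominated convergence, we obtain
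\[
\int\chi^2|\nabla f|^2\Big(\frac{g(|f|)^2}{f^2}-g'(|f|)^2\Big)u^2\omega\le C\|u\|^2,
\]
with $C$ independent of $\eps$. The bracket equals $0$ for $|f|<\eps$ and $3/(4|f|)$ for $|f|>\eps$. Hence $\chi u\nabla f/f\in L^2(dx)$. Now \eqref{eq:energy} with $G=\chi\,(|f|^{1/2}-\eps')_+$ gives $\chi\nabla u\in L^2(dx)$.
\end{proof}

\begin{prop}\label{prop:smooth}
Every point of $\Sigma_1$ is tame.
\end{prop}

\begin{proof}
Take $z=f$ as a coordinate, and choose the others, $y\in\R^{n-1}$, so that $\omega=dy\,dz/|z|$. We treat the side $z>0$; the other side is identical. Functions are extended by zero to $z<0$, and $dx=dy\,dz$.

Let $\chi,\tilde\chi$ be cut-off functions with $\tilde\chi=1$ near $\supp\chi$. Put
\[
\tilde u=\tilde\chi u,\qquad Y_i=\chi X_i,\qquad v_i=Y_iu.
\]
By Lemma~\ref{lem:apriori}, $v_i\in L^2(dx)$. Since $\tilde u\in L^2(\omega)$, we have $\eps^{-1}\int_{z<\eps}|\tilde u|\,dx\to0$. Therefore $Y_i\tilde u=v_i$ as distributions on all of $\R^n$.

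\emph{The regularizing operator.} Let $\Lambda=(1-\Delta_y)^{1/2}$, where $\Delta_y$ is the Euclidean Laplacian. For $0<\delta\le1$ consider the Fourier multipliers
\[
S=\p_z+\Lambda,\qquad R=(1+\delta S)^{-1}.
\]
We have
\[
Rh(\cdot,z)=\delta^{-1}\int_0^\infty e^{-t(\delta^{-1}+\Lambda)}h(\cdot,z-t)\,dt.
\]
So $R$ preserves the functions supported in $z\ge0$. After a Fourier transform in $y$, the operator $(1+\delta\Lambda)R$ is an average of translations to the right. These are contractions of both $L^2(dx)$ and $L^2(\omega)$. Also $\delta\p_zR=1-(1+\delta\Lambda)R$. Together with the one-dimensional Hardy inequality $\|\psi/z\|\le2\|\p_z\psi\|$, this gives
\begin{equation}\label{eq:R}
\|Rh\|_\delta\le C\|h\|,\qquad\text{where}\quad\|\psi\|_\delta=\|\psi\|+\delta\|\p\psi\|+\delta\|\psi/z\|.
\end{equation}
Here $\p$ is the full Euclidean gradient. The same estimate holds with $L^2(dx)$ in place of $L^2(\omega)$. All constants in this proof are independent of $\delta$.

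Put $w_i=Rv_i$. Then $w_i$, $\p w_i$ and $w_i/z$ lie in $L^2(dx)$, and so $w_i\in L^2(\omega)$. Substitute $v_i=(1+\delta S)w_i$ and integrate by parts. This gives
\begin{align}
\langle v_i,w_i\rangle&=\|w_i\|^2+\delta\|\Lambda^{1/2}w_i\|^2+\frac\delta2\int\frac{w_i^2}{z^2}\,dx\ \ge\ \|w_i\|^2,\label{eq:pos}\\
|\langle v_i,\psi\rangle|&=\big|\langle w_i,\psi+\delta(\Lambda\psi-\p_z\psi+\psi/z)\rangle\big|\ \le\ C\|w_i\|\,\|\psi\|_\delta.\label{eq:pair}
\end{align}
The second line holds whenever $\|\psi\|_\delta<\infty$ and $\psi/z\in L^2(dx)$. The integrals on the left converge absolutely. There are no boundary terms, because $w_i^2/z^2$ and $w_i\psi/z^2$ are integrable for $dx$.

\emph{The commutator.} Let $\phi=R\tilde u$. Applying $1+\delta S$ to $Y_i\phi$, we find
\begin{equation}\label{eq:comm}
Y_i\phi=w_i+Rh_i,\qquad h_i=\delta[S,Y_i]\phi.
\end{equation}
If $Y_i=\sum_la_l\p_l$, then $[S,Y_i]=\sum_l(\p_za_l+[\Lambda,a_l])\p_l$. The operators $[\Lambda,a_l]$ act in $y$ only. They have order zero, so they are bounded on $L^2(dy)$ uniformly in $z$. By \eqref{eq:R}, $h_i\in L^2(dx)$ and $\|h_i\|\le C\|\tilde u\|$. In particular $Y_i\phi/z\in L^2(dx)$.

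\emph{The estimate.} We claim that
\begin{equation}\label{eq:test}
\sum_i\langle v_i,Y_i\phi+2(X_i\chi)\phi\rangle=-\langle\chi^2u,\phi\rangle.
\end{equation}
With $\phi^\eps(y,z)=\phi(y,z-\eps)$ in place of $\phi$, this is the equation $\Delta u=u$ tested against $\chi^2\phi^\eps$. We have $|Y_i\phi^\eps-(Y_i\phi)^\eps|\le C\eps|\p\phi|^\eps$, where the superscript again denotes translation. Moreover $\eps\,\p\phi/(z+\eps)\to0$ in $L^2(dx)$. It follows that $Y_i\phi^\eps/z\to Y_i\phi/z$ and $\phi^\eps/z\to\phi/z$ in $L^2(dx)$. This proves \eqref{eq:test}.

Insert \eqref{eq:comm} in \eqref{eq:test}. Use \eqref{eq:pos}, and use \eqref{eq:pair} with $\psi=Rh_i+2(X_i\chi)\phi$. The result is
\[
\sum_i\|w_i\|^2\le C\|\tilde u\|\sum_i\|w_i\|+C\|\tilde u\|^2.
\]
So $w_i$ is bounded in $L^2(\omega)$ as $\delta\to0$, and by \eqref{eq:comm} so is $Y_i\phi$. The function $\chi\phi$ lies in $H_0^1$, because $\|\phi\|_\delta<\infty$. We have just shown that it is bounded there. It converges to $\chi\tilde u$ in $L^2(dx)$, and hence $\chi\tilde u\in H_0^1$.
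\end{proof}

\subsection{Cone points with indefinite Hessian}

\begin{prop}\label{prop:cone}
If $x_0\in\Sigma_2$ and $\mathsf H_{x_0}$ takes both signs, then $x_0$ is tame.
\end{prop}

\begin{proof}
We work on $\{f>0\}$, and all integrals are taken over this set. The other side is obtained by changing the sign of a row of $F$. Orthogonality in $\R^{2\times2}$ refers to the bilinear form $(\cdot,\cdot)$ with $(b,b)=\det b$.

\emph{Choice of a gauge.} Rotate the frame by a constant matrix so that the vectors $b_i=X_iF(x_0)$ are pairwise orthogonal. We may assume that
\[
\det b_1=\lambda>0,\qquad\det b_k=-\mu<0,\qquad\det b_i\le\lambda\ \text{ for all }i.
\]
Fix a small $\delta\in(0,\lambda)$. We choose a vector $b\perp b_1$ as follows.

\emph{Case I.} A second vector, say $b_2$, has positive determinant. Put $b=b_2$.

\emph{Case II.} We have $\det b_i\le0$ for $1<i<k$. These $b_i$ lie in the plane $\{b_1,b_k\}^\perp$, which has signature $(1,1)$. Being pairwise orthogonal, they lie on one line, which is negative or null. Choose $b$ in this plane with
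\[
\det b=\delta,\qquad|(b_i,b)|\le\delta^2\quad\text{for all }i.
\]
If the line is negative, take $b$ orthogonal to it. If it is spanned by a null vector $c$, let $c'$ be the null vector of the plane with $(c,c')=1$, and take $b=tc+\delta c'/(2t)$ with $t$ large.

In both cases write $F=y_1b_1+y_2b+F^\perp$, with $F^\perp$ in the negative definite plane $\{b_1,b\}^\perp$. Put $\rho=(y_1^2+y_2^2)^{1/2}$. On $\{f>0\}$ we have
\begin{equation}\label{eq:gauge}
f\le\lambda y_1^2+y_2^2\det b\le\lambda\rho^2,\qquad|F|\le C_\delta\,\rho,\qquad|\nabla\rho|^2\le1+k\delta^2+o(1).
\end{equation}
Here and below $o(1)$ refers to $x\to x_0$ with $\delta$ fixed. The last bound holds because, at $x_0$, $X_iy_1$ is $1$ for $i=1$ and $0$ otherwise, while $X_iy_2=(b_i,b)/\det b$.

\emph{A Hardy inequality.} On functions of $F$, the field $X_1$ acts as $\p_{y_1}$ plus a field with coefficients $o(1)$. In Case I the same is true of $X_2$ and $\p_{y_2}$. Apply \eqref{eq:hardy} with $X=X_l$ and $a=y_l/\rho^2$, for $l=1,2$ in Case I and for $l=1$ in Case II. By \eqref{eq:gauge}, the sum of the resulting weights is, up to an error $o(1)/f$,
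\begin{align*}
\frac{2(\lambda y_1^2+y_2^2\det b)}{f\rho^2}-\frac1{\rho^2}&\ge\frac1{\rho^2}&&\text{in Case I},\\
\frac{2\lambda y_1^2}{f\rho^2}-\frac1{\rho^2}+\frac{y_1^2}{\rho^4}&\ge\frac1{\rho^2}-\frac{2\delta}f&&\text{in Case II}.
\end{align*}
The field $X_k$ has not been used yet. Since $X_kf(x_0)=0$ and $X_k^2f(x_0)=-2\mu$, inequality \eqref{eq:hardyf} for $X_k$ contributes a further weight $(2\mu-o(1))/f$. Recall that $1/f\ge1/(\lambda\rho^2)$. We choose $\delta$ small and then a small neighbourhood $U$ of $x_0$, and obtain
\begin{equation}\label{eq:conehardy}
\|\nabla\varphi\|^2\ge\Big(1+\frac\mu\lambda\Big)\|\varphi/\rho\|^2,\qquad|\nabla\rho|^2\le1+\frac\mu{2\lambda}\quad\text{on }U\cap\{f>0\}.
\end{equation}
By density this holds for all $\varphi\in H^1_0$ with compact support in $U$.

\emph{The Agmon estimate.} Let $\chi\in C_c^\infty(U)$. By Proposition~\ref{prop:smooth}, the support of $G=\chi\min(1,(\rho-\eps')_+/\eps)$ consists of tame points. Restriction to $\{f>0\}$ preserves the elements of $H^1_0$ supported in $U$, so \eqref{eq:energy} holds on this side. Let $\eps'\to0$ and put $G_\eps=\chi\min(1,\rho/\eps)$. We find that $G_\eps u\in H^1_0$ and, by \eqref{eq:conehardy},
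\[
\|\nabla(G_\eps u)\|\le\|u\nabla G_\eps\|\le\Big(1+\frac\mu{2\lambda}\Big)^{1/2}\|G_\eps u/\rho\|+C\|u\|\le\vartheta\|\nabla(G_\eps u)\|+C\|u\|.
\]
Here $\vartheta<1$ and $C$ do not depend on $\eps$. So $G_\eps u$ is bounded in $H_0^1$, and its limit $\chi u$ lies in $H^1_0$.
\end{proof}

\subsection{The remaining points}

Although tubes have infinite volume, the part very close to $\cZ$ contributes little to the integral which defines thinness.

\begin{lem}\label{lem:thin}
Let $W\subset\cZ$ be a compact subset of a chart in which \eqref{eq:det} holds. Then $W$ is thin provided that, for small $\eps$ and all $t>0$,
\begin{equation}\label{eq:thin}
\big|W^\eps\cap\{|f|\le t\}\big|\le C\eps^4t.
\end{equation}
\end{lem}

\begin{proof}
We first show that on a fixed neighbourhood of $W$, for some $\sigma>0$,
\begin{equation}\label{eq:decay}
\int_{|f|\le t}\min(1,u^2)\,\omega\le Ct^\sigma.
\end{equation}
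Where $|\nabla f|\ge|f|^{1/4}$ we have $u^2/|f|\le|f|^{1/2}u^2|\nabla f|^2/f^2$. By Lemma~\ref{lem:apriori}, this region contributes $O(t^{1/2})$. On the rest we bound $\min(1,u^2)$ by $1$, divide the range of $|f|$ dyadically, and use Lemma~\ref{lem:sublevel}. This proves \eqref{eq:decay}.

Hence the region $|f|\le\eps^{4/\sigma}$ contributes $O(\eps^4)$. The rest of $W^\eps$ is covered by $O(\log(1/\eps))$ sets $\{t/2<|f|\le t\}$. By \eqref{eq:thin}, each of them meets $W^\eps$ in a set of $\omega$-measure $O(\eps^4)$.
\end{proof}

\begin{prop}\label{prop:free}
If $q=0$ and \emph{(G2)} holds, then $\Delta$ is essentially self-adjoint.
\end{prop}

\begin{proof}
By Propositions~\ref{prop:smooth} and~\ref{prop:cone}, a non-tame point lies either in some $\Sigma_j$ with $j\ge3$, or in the set $\Sigma'\subset\Sigma_2$ where $\mathsf H_x$ is semidefinite. We cover these sets by countably many compact sets satisfying \eqref{eq:thin}. Proposition~\ref{prop:remove} then finishes the proof.

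For a small compact subset of $\Sigma_j$ with $j\ge3$, estimate \eqref{eq:thin} follows from \eqref{eq:det2}, since $j^2-j\ge6$.

Let $x\in\Sigma'$. The determinant is semidefinite on $L_x=dF(\cD_x)$, so $\dim L_x\le2$. Divide $\Sigma'$ into locally closed pieces on which $\dim L_x$ and $\rank\mathsf H_x$ are constant. Let $W$ be a small compact subset of one piece. Then $L_x$ depends continuously on $x\in W$, so the constants below are uniform. Put
\[
V(\eps,t)=\sup_{x\in W}\big|K_\eps(L_x)\cap\{|\det|\le t\}\big|.
\]
We use the following observation. If $\det$ is definite on a plane $\Pi$, then on every translate of $\Pi$ the set $\{|\det|\le t\}$ has area at most $Ct$. This is seen by completing the square.

\emph{Rank two.} Here $L_x$ is a definite plane. The projection of $K_\eps(L_x)$ along $L_x$ has area $O(\eps^4)$, so $V\le C\eps^4t$. Lemma~\ref{lem:tube} with $l=n-4$ gives \eqref{eq:thin}.

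In the other two cases, (G2) allows us to assume that $W$ lies in a submanifold of dimension at most $n-5$. By Lemma~\ref{lem:tube}, it is then enough to show that $V\le C\eps^3t$.

\emph{Rank one.} The space $L_x^\perp$ has dimension at least two. It is not totally isotropic, since otherwise $L_x=L_x^\perp$ and $\mathsf H_x=0$. So $L_x$ lies in a non-degenerate hyperplane. This hyperplane contains a definite plane $\Pi$. The projection of $K_\eps(L_x)$ along $\Pi$ has area $O(\eps\cdot\eps^2)$, and the bound follows.

\emph{Rank zero.} There are linear coordinates $(\xi,\zeta)\in\R^2\times\R^2$ in which $\det=\xi\cdot\zeta$ and $L_x\subset\{\zeta=0\}$. The map $(\xi,\zeta)\mapsto(\eps^{1/2}\xi,\eps^{-1/2}\zeta)$ preserves the determinant and the volume. It sends $K_\eps(L_x)$ into a ball of radius $C\eps^{3/2}$. The bound follows from \eqref{eq:det2}.
\end{proof}

\section{Failure of essential self-adjointness}\label{sec:failure}

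We use two published results, for small balls near a given point.

By~\cite{NSW}, Lebesgue measure is doubling on the balls $\BB(x,r)$. Moreover, if the $Y_l$ are brackets of lengths $m_l$ and $|t_l|\le r^{m_l}$, then $\exp(\sum t_lY_l)$ moves points by a distance $O(r)$.

Suppose next that the density of $\omega$ is an $A_2$ weight for these balls. This means that the product of the Lebesgue means of $\Phi$ and $\Phi^{-1}$ over a ball is bounded. Then $\omega$ is doubling. Write $[g]_{x,r}$ for the quadratic mean of $g$ over $\BB(x,r)$ with respect to $\omega$. The weighted Sobolev,	mean value and Harnack inequalities of Lu~\cite{Lu} give $C$ and $\alpha>0$ such that
\begin{align}
\|\varphi\|&\le Cr\|\nabla\varphi\|&&\text{for }\varphi\in C_c^\infty(\BB(x,r)),\label{eq:lu1}\\
\osc_{\BB(x,\theta r)}h&\le C\theta^\alpha[h]_{x,r}&&\text{for small }\theta>0.\label{eq:lu2}
\end{align}
Here $h$ is any element of the closure of the smooth functions in the weighted Sobolev norm on $\BB(x,r)$ which satisfies $\langle\nabla h,\nabla\varphi\rangle=0$ for all $\varphi\in C_c^\infty(\BB(x,r))$. These test functions need not vanish on $\cZ$.

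\begin{prop}\label{prop:fail}
Let $q\ge1$. If a main stratum $W$ has an accessible point $x_0$, then $\Delta$ is not essentially self-adjoint.
\end{prop}

\begin{proof}
Since $\omega(M)<\infty$, the constant function $1$ lies in $D(\Delta^*)$. We show that it is not in the domain of the closure of $\Delta$. Near $x_0$ we have $W=\{F=0\}$ and $\Phi\asymp|F|$.

\emph{The $A_2$ condition.} On $\BB(x,r)$ we have $|F-F(x)|\le C_0r$. The condition is therefore clear if $|F(x)|\ge2C_0r$. Otherwise $\Phi\le Cr$ on the ball, and we must bound the mean of $1/|F|$ by $C/r$.

By accessibility there are two components $F_1,F_2$ of $F$ and horizontal fields $V_1,V_2$ such that $(V_iF_j)$ is the identity matrix. With $\varrho=(F_1^2+F_2^2)^{1/2}\le|F|$ we have, as distributions,
\[
\dive\frac{F_1V_1+F_2V_2}{\varrho}=\frac1\varrho+O(1).
\]
Integrate this against a $1/r$-Lipschitz cut-off function equal to $1$ on $\BB(x,r)$ and to $0$ outside $\BB(x,2r)$. We get $\int_{\BB(x,r)}dx/\varrho\le C|\BB(x,2r)|/r$, as required.

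\emph{A lower bound for the volume.} By accessibility, the normal space of $W$ has a basis of brackets $Y_l$ whose lengths $m_l$ add up to at most $4$. The map $(x,t)\mapsto\exp(\sum t_lY_l)(x)$, with $x\in W$, is a diffeomorphism near $(x_0,0)$. Let $\nu$ be a smooth probability measure on a small neighbourhood of $x_0$ in $W$. The image of $(\supp\nu\cap\BB(x,2r))\times\{|t_l|\le r^{m_l}\}$ lies in $\BB(x,Cr)$. Its Lebesgue measure is at least $cr^4\nu(\BB(x,2r))$. For $x\in W$ we have $\Phi\le Cr$ on $\BB(x,r)$. By doubling,
\begin{equation}\label{eq:lower}
\omega(\BB(x,r))\ge cr^3\nu(\BB(x,2r)),\qquad x\in\supp\nu.
\end{equation}

\emph{A trace estimate.} Let $w=1-\varphi$, with $\varphi\in C_c^\infty(M\setminus\cZ)$ real. Put
\[
\sigma(x,r)=\inf_{t\in\R}[w-t]_{x,r},\qquad e(x,r)=r^2[\Delta w]_{x,r}.
\]
Since $w$ is constant near $\cZ$, we have $\langle\nabla w,\nabla\psi\rangle=-\langle\Delta w,\psi\rangle$ for all $\psi\in C^\infty(M)$.

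Let $h$ minimize the energy among the functions for which $w-h$ lies in the closure of $C_c^\infty(\BB(x,r))$. Testing with $w-h$ and using \eqref{eq:lu1} gives $[w-h]_{x,r}\le Ce(x,r)$. Apply \eqref{eq:lu2} to $h-t$ and use doubling. For a fixed small $\theta$ we obtain
\[
\sigma(x,\theta r)\le\tfrac12\sigma(x,r)+Ce(x,r).
\]
The $\omega$-means of $w$ over $\BB(x,r)$ and $\BB(x,\theta r)$ differ by at most $C\sigma(x,r)$. Fix a small $r_0$ and sum over $r_j=\theta^jr_0$. For $x\in\supp\nu$ this yields
\[
1=w(x)\le C\|w\|+C\sum_{j\ge0}e(x,r_j).
\]
If $x\in\BB(y,r)$, then $\BB(y,r)\subset\BB(x,2r)$. Hence \eqref{eq:lower} and Fubini's theorem give
\[
\int e(x,r)^2d\nu(x)=r^4\int|\Delta w(y)|^2\int_{\BB(y,r)}\frac{d\nu(x)}{\omega(\BB(x,r))}\,\omega(dy)\le Cr\|\Delta w\|^2.
\]
As $\sum r_j^{1/2}<\infty$, we conclude that
\[
1\le C\big(\|1-\varphi\|+\|\Delta\varphi\|\big)
\]
with $C$ independent of $\varphi$. So $1$ cannot be approximated in the graph norm by elements of $C_c^\infty(M\setminus\cZ)$.
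\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:ars} and~\ref{thm:main}]
By Proposition~\ref{prop:generic} we may assume (G1)--(G3). The case $q=0$, which contains Theorem~\ref{thm:ars}, is Proposition~\ref{prop:free}. Let $q\ge1$. If \eqref{eq:crit} holds, apply Proposition~\ref{prop:high}. If it does not, then a main stratum of codimension at most $\kappa+1$ is non-empty, because the main strata are dense in $\cZ_\pm$. By (G3), Proposition~\ref{prop:fail} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:types}]
The type is exceptional exactly when $q\ge1$ and either $q\le\kappa$, or $s\ge3$ and $p\le\kappa$. The first assertion therefore follows from Theorem~\ref{thm:main}.

For the second, take the structure given by Proposition~\ref{prop:generic}(2). Bracket generation and (G1) are open conditions. An accessible point persists under small perturbations, by the implicit function theorem. So Proposition~\ref{prop:fail} applies to all nearby structures.
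\end{proof}

\section{Transversality of the bracket matrix}\label{sec:jets}

We now prove Proposition~\ref{prop:generic}. The values of the brackets at a point cannot always be varied freely: if two brackets vanish there, so does their commutator. We first show that this is the only obstruction, and then that generic structures avoid it. We use the Poincar\'e--Birkhoff--Witt (PBW) theorem, and the fact that commuting elements of $\ff$ are proportional. The latter holds because every subalgebra of a free Lie algebra is free~\cite{Reu}.

\subsection{Variations of brackets}

Let $J$ be the space of jets at $0\in\R^n$, of a fixed large order, of $k$-tuples of vector fields. If $k<n$, we require the fields to be independent at $0$. Each $B_r$ with $r\le s+2$ is a polynomial map $J\to\Hom(\ff_{\le r},\R^n)$. For a given jet put
\[
j=\min\{r:\ker B_r\ne0\},\qquad j'=\min\{r:\dim\ker B_r\ge2\}.
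\]

\begin{lem}\label{lem:subm}
The map $B_r$ is a submersion at every jet for which $r<j+j'$.
\end{lem}

\begin{proof}
Fix vector fields with the given jet, a degree $l<j+j'$, a linear form $\ell$ on $\ff_l$, and a constant vector field $\xi$. We construct a first order variation of the fields which does not change $B_{l-1}$ and which changes $v(0)$ by $\ell(v)\xi$ for $v\in\ff_l$. By triangularity this proves the lemma.

The elements $v\in\ff$ with $v(0)=0$ form a subalgebra. Let $\fg$ be the graded subalgebra spanned by their components of highest degree. Then $[\fg,\fg]$ has no non-zero element of degree less than $j+j'$. Let $\cT$ be the tensor algebra on $e_1,\dots,e_k$, which is the enveloping algebra of $\ff$, and let $\cT_+$ be its part of positive degree.

Let $\fg'$ be the subalgebra generated by $\fg_{<l}$. By the PBW theorem, $\ff\cap\fg'\cT=\fg'$. Hence
\[
\ff_l\cap\fg\cT_+\subset\ff_l\cap\fg'\subset\ff_l\cap[\fg,\fg]=0.
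\]
So $\ell$ extends to a form on $\cT_l$ which vanishes on $\cT_l\cap\fg\cT_+$. The forms $\ell_i(w)=\ell(we_i)$ on $\cT_{l-1}$ then vanish on $\cT_{l-1}\cap\fg\cT$.

Let $Y_1,Y_2,\dots$ be a homogeneous basis of a graded complement of $\fg$ in $\ff$. By the PBW theorem, the ordered monomials $Y^\beta$ form a basis of a complement of $\fg\cT$ in $\cT$. The vectors $Y_1(0),Y_2(0),\dots$ are independent by the definition of $\fg$. So the functionals $\phi\mapsto Y^\beta\phi(0)$ are independent. Choose smooth functions $\phi_i$ such that
\begin{equation}\label{eq:phi}
w\phi_i(0)=\begin{cases}0,&\deg w<l-1,\\\ell_i(w),&\deg w=l-1,\end{cases}
\end{equation}
for all $w=Y^\beta$ of degree at most $l-1$.

By induction on the degree, \eqref{eq:phi} holds for all homogeneous $w\in\cT$ of degree at most $l-1$. Indeed, let $w=gw'$ with $g\in\fg$ homogeneous. There is $g'\in\ff$ of lower degree with $g'(0)=g(0)$. Then $gw'\phi_i(0)=g'w'\phi_i(0)=0$.

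Now vary $X_i$ in the direction $V_i=\phi_i\xi$. Write a homogeneous $v\in\ff$ as $v=\sum_iw_ie_i$ in $\cT$. By induction on the degree, the variation of the vector field $v$ is $\sum_i\mathrm{ad}(w_i)V_i$, where $\mathrm{ad}$ is extended multiplicatively to $\cT$. Expand by the Leibniz rule and use \eqref{eq:phi}. At $0$ the variation vanishes if $\deg v<l$. If $\deg v=l$, it equals $\sum_i\ell_i(w_i)\xi=\ell(v)\xi$.
\end{proof}

Let $J^0\subset J$ be the open set where $j+j'>s$. Then $B$ is a submersion on $J^0$.

\begin{lem}\label{lem:avoid}
The semialgebraic set $J\setminus J^0$ has codimension greater than $n$.
\end{lem}

\begin{proof}
It is empty if $k=n$. Let $k<n$, so that $j\ge2$. Consider the jets with given values of $j$ and $j'$, where $j+j'\le s$. At these jets $B_{j'}$ is a submersion. Its kernel contains a line in $\ff_{\le j}$, and a plane in $\ff_{\le j'}$ through this line. Such flags depend on $n_j+n_{j'}-3$ parameters, and each imposes $2n$ conditions. So the codimension is at least $2n+3-n_j-n_{j'}$. It remains to see that $n\ge n_j+n_{j'}$.

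The numbers $d_l=\dim\ff_l$ are non-decreasing for $l\ge2$, because $\mathrm{ad}(e_1)$ is injective on $\ff_l$. Also $d_3-n_2=(k^3-k)/3-k(k+1)/2\ge-1$. Therefore
\[
n-1-n_{j'}\ge n_{j+j'-1}-n_{j'}\ge d_3+\dots+d_{j+1}=n_j+d_{j+1}-n_2\ge n_j-1.\qedhere
\]
\end{proof}

\subsection{The position of the distribution relative to the strata}

Each of $\cZ_{01}$, $\Sigma_2$ and $\cZ_{10}$ is locally defined by the rank of a single linear map $T$. We have $T=B$ for the first two and $T=P$ for the third. The normal space of the rank locus is $\Hom(\ker T,\coker T)$. If $v(0)=0$, then the derivative of $v$ along a field $Y$ at $0$ is $[Y,v](0)$. So the Schur complement $F$ satisfies
\begin{equation}\label{eq:normal}
YF(0)=\big(v\mapsto[Y,v](0)\bmod\im T\big)\in\Hom(\ker T,\coker T).
\end{equation}
Thus accessibility, and the condition $\rank\mathsf H\ge2$, make sense for jets. Each is expressed by the non-vanishing of some minors built from $B_{s+2}$.

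\begin{lem}\label{lem:dense}
\begin{enumerate}
\item If $q=0$ and $n\ge4$, the jets with $\rank\mathsf H\ge2$ are dense among the jets in $J^0$ for which $B$ has corank two.
\item Let $q\ge1$, and let $\cO$ be $\cO_{01}$ with $q\le\kappa$, or $\cO_{10}$ with $p\le\kappa$ and $s\ge3$. Then $J^0\cap B^{-1}(\cO)$ is non-empty, and the accessible jets are dense in it.
\end{enumerate}
\end{lem}

\begin{proof}
If $k=n$, the jets of corank two form an irreducible variety, so one example proves (1). Take $X_i=\p_i$ for $i\le n-2$, $X_{n-1}=x_1\p_{n-1}$ and $X_n=x_2\p_n$. Then $\mathsf H=t_1t_2$.

Let $k<n$, so that $s\ge2$. In all cases of the lemma $\dim\ff_s\ge2$, that is, $(k,s)\ne(2,2)$. Let $m$ be the codimension of the rank locus. By \eqref{eq:normal}, the required condition depends only on $B_r$, where $r$ is given by the following table.
\begin{center}
\begin{tabular}{l|c|c}
&$T=B$&$T=P$\\\hline
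$(k,m)\ne(2,3)$&$r=s+1$&$r=s$\\
$(k,m)=(2,3)$&$r=s+2$&$r=s+1$
\end{tabular}
\end{center}
In the second row $\dim\ff_s=p+q\ge3$, so $s\ge4$.

Since $B$ is a submersion on $J^0$, a dense open part of the jets under consideration has $j'\ge j\ge s$ if $T=B$, and has $j=s-1$, $j'\ge s$ if $T=P$. On this part $r<j+j'$, so $B_r$ is a submersion. The rank locus in $\Hom(\ff_{\le r},\R^n)$ is irreducible. For density it is therefore enough to find one linear map in this locus which satisfies the condition.

With indices modulo $k$, put $v_l=\mathrm{ad}(e_l)^{s-1}e_{l+1}\in\ff_s$. Let $\ell_l$ be the linear form on $\ff_{s+1}$ which equals $1$ on $[e_l,v_l]$ and vanishes on all other multidegrees. Since $(k,s)\ne(2,2)$, a comparison of multidegrees shows that $\ell_l([e_i,v_{i'}])=0$ unless $i=i'=l$. In particular the $v_l$ are independent.

\emph{Corank two.} Take $\ker B=\mathrm{span}(v_1,v_2)$, and let the induced map $\ff_{s+1}\to\coker B\simeq\R^2$ be $(\ell_1,\ell_2)$. Then $\mathsf H=t_1t_2$.

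\emph{The orbit $\cO_{01}$.} Take for $\ker B$ a subspace of $\ff_s$ of dimension $m=q+1$ containing $v_1,\dots,v_{\min(k,m)}$. Let the map $\ff_{s+1}\to\coker B\simeq\R$ be $\sum_l\ell_l$. Then the vectors $X_iF$ span a space of dimension $\min(k,m)$. This equals $m$ unless $(k,m)=(2,3)$. In that case $\mathrm{ad}([e_1,e_2])$ is injective on $\ff_s$. So $[X_1,X_2]F$ can be prescribed by choosing the map on $\ff_{s+2}$.

\emph{The orbit $\cO_{10}$.} Take $\ker P=\R v$ with $v\in\ff_{s-1}$. The elements $[e_i,v]$ are independent, since $s\ge3$. We have $\dim\ff_s\ge m=p+1$. So there is a surjection $\ff_s\to\coker P$ which has rank $\min(k,m)$ on their span. If $(k,m)=(2,3)$, then $[[e_1,e_2],v]\ne0$ because $s\ge4$. So $[X_1,X_2]F$ can again be prescribed.

It remains to show that the set in (2) is non-empty. For $\cO_{01}$, let $\fg$ be the sum of a subspace of $\ff_s$ of dimension $q+1$, a hyperplane of $\ff_{s+1}$, and $\ff_{>s+1}$. For $\cO_{10}$, let $\fg$ be the sum of a line in $\ff_{s-1}$, a subspace of $\ff_s$ of dimension $q-1$, and $\ff_{>s}$. In both cases $\fg$ is a subalgebra of codimension $n$. It defines a homogeneous space of the free nilpotent group of step $s+1$. The fields induced by $e_1,\dots,e_k$ on this space have isotropy algebra $\fg$ at the base point. Their jet lies in $J^0\cap B^{-1}(\cO)$.
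\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:generic}]
(1) We apply Thom's jet transversality theorem to sections of $\Hom(E,TM)$, in finitely many trivializing charts. Every semialgebraic subset of $J$ is a finite union of submanifolds.

By Lemma~\ref{lem:avoid}, all jets of a generic structure lie in $J^0$. There $B$ is a submersion, so transversality of the jet extension to the submanifolds $J^0\cap B^{-1}(\cO_{ij})$ is equivalent to (G1).

A nowhere dense semialgebraic subset of a semialgebraic manifold has smaller dimension. So by Lemma~\ref{lem:dense}, if $q=0$ and $n\ge4$, the jets in $J^0$ of corank two with $\rank\mathsf H\le1$ have codimension at least $5$. This gives (G2). If $n<4$, then (G1) already implies $\Sigma_2=\emptyset$.

In the same way, in a main stratum of codimension $m\le\kappa+1$, the inaccessible points generically lie in a countable union of submanifolds of dimension less than $n-m$. They cannot fill the stratum. This gives (G3).

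(2) Start with the inclusion of a distribution $E\subset TM$ of rank $k$, and choose a chart centred at any point. Lemma~\ref{lem:dense}(2) provides a germ of $k$ vector fields with an accessible jet. After a linear change of coordinates, this germ agrees with the given frame at the origin. We glue the two with a cut-off function of small support. The result is an injective morphism $E\to TM$ with that germ.

At an accessible point $dF$ is surjective, so such a point persists under small perturbations. By the proof of (1), an arbitrarily small perturbation satisfies (G1). It can be taken bracket generating as well. Indeed, straightening $X_1$ shows that the vectors $\mathrm{ad}(X_1)^lX_2(0)$, $0\le l\le2n$, depend submersively on the jet. They fail to span $\R^n$ only in codimension $n+2$.
\end{proof}

\appendix

\section{A sublevel set estimate}\label{app}

\begin{lem}\label{lem:sublevel}
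Let $f=\det F$, where $F$ is a submersion with values in $\R^{j\times j}$, and let the fields $X_i$ be bracket generating. On every compact subset of the chart there are $C,\sigma>0$ such that
\[
\big|\{|f|\le t,\ |\nabla f|\le t^{1/4}\}\big|\le Ct^{1+\sigma},\qquad0<t\le1.
\]
\end{lem}

\begin{proof}
For a fixed smooth function $g$ and $0<\eta\le1$ we have
\begin{equation}\label{eq:jac}
\big|\{|f|\le t,\ |g|\le t',\ |df\wedge dg|\ge\eta\}\big|\le Ctt'\eta^{-n-1}.
\end{equation}
To see this, cover the set by $O(\eta^{-n})$ Euclidean balls of radius $c\eta$ centred in it. If $c$ is small, then on each ball the functions $f$, $g$ and $n-2$ of the coordinates form an injective map with Jacobian at least $c\eta$ in absolute value. A change of variables gives \eqref{eq:jac}.

Let $m_l$ be the maximum of $|X_{i_1}\cdots X_{i_l}f|$ over all words of length $l$. By bracket generation, $|df|\le C\max_{1\le l\le r}m_l$ for some $r$. We may assume that $t$ is small. Put
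\[
\eta_1=t^{1/4},\qquad\eta_{l+1}=\eta_l^{1/(2n+3)}.
\]
By \eqref{eq:det1}, the part of our set where $|df|\le C\eta_r$ has measure $O(t\eta_r^{1/2})$.

At any other point of the set, $m_1\le\eta_1$ and $m_l>\eta_l$ for some $l\le r$. So there are $1\le l<r$, a function $g=X_{i_1}\cdots X_{i_l}f$ and an index $i$ such that $|g|\le\eta_l$ and $|X_ig|>\eta_{l+1}$. Contracting $df\wedge dg$ with $X_i$ gives
\[
C|df\wedge dg|\ge|X_ig|\,|df|-|X_if|\,|dg|\ge c\eta_{l+1}\eta_r-C\eta_1\ge c'\eta_{l+1}^2.
\]
By \eqref{eq:jac}, the points with a given $g$ form a set of measure at most $Ct\eta_l\eta_{l+1}^{-2n-2}=Ct\eta_{l+1}$. There are finitely many choices of $g$, and each $\eta_l$ is a positive power of $t$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABS} A.~Agrachev, U.~Boscain, M.~Sigalotti. A Gauss--Bonnet-like formula on two-dimensional almost-Riemannian manifolds. \emph{Discrete Contin. Dyn. Syst.} 20 (2008), 801--822.

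\bibitem{BR} D.~Barilari, L.~Rizzi. A formula for Popp's volume in sub-Riemannian geometry. \emph{Anal. Geom. Metr. Spaces} 1 (2013), 42--57.

\bibitem{Bes} I.~Beschastnyi. Closure of the Laplace--Beltrami operator on 2D almost-Riemannian manifolds and semi-Fredholm properties of differential operators on Lie manifolds. \emph{Results Math.} 78 (2023), 59.

\bibitem{BBP} I.~Beschastnyi, U.~Boscain, E.~Pozzoli. Quantum confinement for the curvature Laplacian $-\Delta+cK$ on 2D-almost-Riemannian manifolds. \emph{Potential Anal.} (2021), arXiv:2011.03300.

\bibitem{BQ} I.~Beschastnyi, H.~Quan. Self-adjointness criteria and self-adjoint extensions of the Laplace--Beltrami operator on $\alpha$-Grushin manifolds. arXiv:2305.08280 (2023).

\bibitem{BCGM} U.~Boscain, G.~Charlot, M.~Gaye, P.~Mason. Local properties of almost-Riemannian structures in dimension 3. \emph{Discrete Contin. Dyn. Syst.} 35 (2015), 4115--4147.

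\bibitem{BL} U.~Boscain, C.~Laurent. The Laplace--Beltrami operator in almost-Riemannian geometry. \emph{Ann. Inst. Fourier} 63 (2013), 1739--1770.

\bibitem{BP} U.~Boscain, D.~Prandi. Self-adjoint extensions and stochastic completeness of the Laplace--Beltrami operator on conic and anticonic surfaces. \emph{J. Differential Equations} 260 (2016), 3234--3269.

\bibitem{CdV} Y.~Colin de Verdi\`ere. Pseudo-laplaciens I. \emph{Ann. Inst. Fourier} 32 (1982), 275--286.

\bibitem{DM} F.~Duzaar, G.~Mingione. Gradient estimates via non-linear potentials. \emph{Amer. J. Math.} 133 (2011), 1093--1149.

\bibitem{FPR2} V.~Franceschi, D.~Prandi, L.~Rizzi. Recent results on the essential self-adjointness of sub-Laplacians, with some remarks on the presence of characteristic points. \emph{S\'emin. Th\'eor. Spectr. G\'eom.} 33 (2015--2016), 1--15.

\bibitem{FPR} V.~Franceschi, D.~Prandi, L.~Rizzi. On the essential self-adjointness of singular sub-Laplacians. \emph{Potential Anal.} 53 (2020), 89--112.

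\bibitem{Fri} K.~O.~Friedrichs. The identity of weak and strong extensions of differential operators. \emph{Trans. Amer. Math. Soc.} 55 (1944), 132--151.

\bibitem{GMP} M.~Gallone, A.~Michelangeli, E.~Pozzoli. Quantum geometric confinement and dynamical transmission in Grushin cylinder. \emph{Rev. Math. Phys.} 34 (2022), 2250018.

\bibitem{GN} N.~Garofalo, D.-M.~Nhieu. Lipschitz continuity, global smooth approximations and extension theorems for Sobolev functions in Carnot--Carath\'eodory spaces. \emph{J. Anal. Math.} 74 (1998), 67--97.

\bibitem{GJ} R.~Ghezzi, F.~Jean. Hausdorff volume in non equiregular sub-Riemannian manifolds. \emph{Nonlinear Anal.} 126 (2015), 345--377.

\bibitem{Lu} G.~Lu. Weighted Poincar\'e and Sobolev inequalities for vector fields satisfying H\"ormander's condition and applications. \emph{Rev. Mat. Iberoamericana} 8 (1992), 367--439.

\bibitem{Mas} J.~Masamune. Essential self-adjointness of Laplacians on Riemannian manifolds with fractal boundary. \emph{Comm. Partial Differential Equations} 24 (1999), 749--757.

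\bibitem{NSW} A.~Nagel, E.~M.~Stein, S.~Wainger. Balls and metrics defined by vector fields I: Basic properties. \emph{Acta Math.} 155 (1985), 103--147.

\bibitem{NN} G.~Nenciu, I.~Nenciu. On confining potentials and essential self-adjointness for Schr\"odinger operators on bounded domains in $\R^n$. \emph{Ann. Henri Poincar\'e} 10 (2009), 377--394.

\bibitem{PRS} D.~Prandi, L.~Rizzi, M.~Seri. Quantum confinement on non-complete Riemannian manifolds. \emph{J. Spectr. Theory} 8 (2018), 1221--1280.

\bibitem{RS} M.~Reed, B.~Simon. \emph{Methods of Modern Mathematical Physics II}. Academic Press, 1975.

\bibitem{Reu} C.~Reutenauer. \emph{Free Lie Algebras}. Oxford University Press, 1993.

\bibitem{Sav} G.~Savar\'e. Regularity results for elliptic equations in Lipschitz domains. \emph{J. Funct. Anal.} 152 (1998), 176--201.

\bibitem{Ser} J.~Serrin. Local behavior of solutions of quasi-linear equations. \emph{Acta Math.} 111 (1964), 247--302.

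\bibitem{VG} A.~M.~Vershik, V.~Ya.~Gershkovich. Nonholonomic dynamical systems, geometry of distributions and variational problems. In \emph{Dynamical Systems VII}, Encyclopaedia Math. Sci. 16, Springer, 1994, 1--81.

\end{thebibliography}

\end{document}
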